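\documentclass[11pt]{amsart}
\usepackage{amsfonts,amssymb,amsmath,amsthm}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{notion}[theorem]{}
\newtheorem{question}[theorem]{Question}

\newcommand{\K}{\mathrm{K}}
\newcommand{\KK}{\mathrm{KK}}
\newcommand{\Cu}{\mathrm{Cu}}
\newcommand{\cu}{\mathrm{cu}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\her}{\operatorname{her}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\bB}{\mathbf{B}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Real rank zero and stable rank one]{The Elliott conjecture for simple $C^*$-algebras of real rank zero and stable rank one}
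\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In this paper, we prove that simple, separable, nuclear $C^*$-algebras of real rank zero and stable rank one satisfying the UCT are classified by scaled ordered K-theory. Neither $\mathcal Z$-stability nor comparison is assumed, so the theorem covers the recently discovered algebras with perforated $\K_0$. In particular, the total Cuntz semigroup is a complete invariant for the unital algebras in this class. The main tool is the Cuntz semigroup with coefficients in $C^*(\mathbb F_\infty)$. We show that it classifies the unital homomorphisms from an arbitrary unital $C^*$-algebra into a finite one.
\end{abstract}

\maketitle

\section*{Introduction}

Elliott's programme began with the suggestion that ordered K-theory might classify separable nuclear $C^*$-algebras of real rank zero and stable rank one (\cite{El}; see \cite{Ro2} for the history). In the non-simple case the invariant has had to grow. Total K-theory suffices for real rank zero AH algebras with slow dimension growth \cite{DG}. An and Liu introduced the total Cuntz semigroup in \cite{AL1}, where they also recorded the question whether total K-theory classifies all algebras of real rank zero and stable rank one. Non-simple nuclear counterexamples are now known for both invariants \cite{AL2,AEGL}.

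The simple case has remained open. The counterexamples of R\o rdam \cite{Ro3} and Toms \cite{To} to later forms of the conjecture have non-zero real rank. Under the UCT, the conjecture holds when $\K_0$ is weakly unperforated: the algebra then has strict comparison, so it is $\mathcal Z$-stable (unless elementary) by the solution of the Toms--Winter conjecture \cite{EHS,OA}, and the classification theorem applies \cite{Li2,TWW,CGSTW}. However, weak unperforation is not automatic. An, Gong and Liu \cite{AGL} have constructed a simple crossed product $C(X)\rtimes\mathbb Z$ of real rank zero and stable rank one whose $\K_0$-group is not weakly unperforated. Such an algebra is not $\mathcal Z$-stable. We prove the conjecture, under the UCT, with no regularity hypothesis.

\begin{theorem}\label{main}
Let $A$ and $B$ be unital, simple, separable, nuclear $C^*$-algebras of real rank zero and stable rank one which satisfy the UCT. Then $A\cong B$ if and only if
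$$(\K_0(A),\K_0^+(A),[1_A],\K_1(A))\cong(\K_0(B),\K_0^+(B),[1_B],\K_1(B)).$$
Moreover, every isomorphism of these invariants is induced by an isomorphism $A\to B$.
\end{theorem}

The non-unital case and the completeness of the total Cuntz semigroup follow (Corollaries \ref{nonunital} and \ref{totalcu}).

The proof rests on a classification of homomorphisms which requires no nuclearity, simplicity or rank condition. Like the total Cuntz semigroup, the invariant adds coefficients to the Cuntz semigroup. Here the coefficient algebra is a full free group algebra.

\begin{theorem}\label{free}
Let $\phi,\psi:A\to B$ be unital homomorphisms between unital $C^*$-algebras. The following are equivalent.

{\rm (i)} $\Cu(\phi\otimes\id)\le\Cu(\psi\otimes\id)$ as maps from $\Cu(A\otimes_{\max}C^*(\mathbb F_\infty))$ to $\Cu(B\otimes_{\max}C^*(\mathbb F_\infty))$.

{\rm (ii)} There is a net of isometries $v_\lambda\in B$ with $\|\psi(a)v_\lambda-v_\lambda\phi(a)\|\to0$ for all $a\in A$.

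In particular, if $B$ is finite, then $\phi$ and $\psi$ are approximately unitarily equivalent if and only if the two maps in {\rm (i)} agree.
\end{theorem}

A Cuntz comparison with coefficients provides, for each tuple of states, an element which looks like an intertwiner to those states and depends continuously on them. Ky Fan's minimax inequality then gives one element that works for all states. To deduce Theorem \ref{main} we remove the coefficients. Their representations of small dimension are controlled by the order on $\K_0$, and all the others by traces.

Several ideas are adapted from earlier work. Cuntz semigroups with coefficients in $C(\mathbb T)$ appear in \cite{ADPS}. Theorem \ref{free} is modelled on Kirchberg's separation theorem for cones of completely positive maps (cf.\ \cite{KR}), with Cuntz classes in place of ideals and a fixed point theorem in place of the Hahn--Banach theorem. Lemma \ref{large} is close in spirit to Fu's work on tensor products \cite{Fu}. Sequences that are null in the Cuntz sense are used in \cite{FLL}, and the compression of Cuntz pairs comes from \cite{DE}. The lifting arguments follow Schafhauser \cite{Sc1,Sc2} and \cite{CGSTW}, with these null sequences replacing the trace-kernel ideal. We use two recent theorems as inputs: uniform property $\Gamma$ under real rank zero \cite{OA}, and Szab\'o's KK-uniqueness theorem \cite{Sz}. Both are stated in Section 1.

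The paper is arranged as follows. Section 1 contains the preliminaries. In Section 2 we prove Theorem \ref{free}, and in Section 3 we remove the coefficients. Section 4 gives existence and uniqueness of homomorphisms modulo null sequences. We lift these homomorphisms in Section 5 and complete the classification in Section 6.

\section{Preliminaries}

\begin{notion}\label{class}
({\bf The class $\cA$}) Let $\cA$ be the class of unital, simple, separable, nuclear, infinite-dimensional $C^*$-algebras of real rank zero and stable rank one. For $B\in\cA$ put $\bB=B\otimes\cK$ and $V(B)=\K_0^+(B)$. We often write a projection for its class, and $kz$ for the direct sum of $k$ copies of $z$. The following facts are standard.

(1) Projections in $\bB$ have cancellation, and $V(B)$ has Riesz refinement \cite{Zh1}. The non-zero elements of $V(B)$ are order units, are downward directed, and are not minimal. We fix non-zero $z_n\in V(B)$ with $2z_{n+1}\le z_n$ such that every non-zero element dominates some $z_n$.

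(2) States on $\K_0(B)$ come from traces \cite{BR,Ha}. Hence, if $\tau(e)<\tau(z)$ for all $\tau\in T(B)$, then $ke\le kz$ for some $k\geq 1$.

(3) For each non-zero projection $p\in\bB$, the natural map $\pi_j(U(p\bB p))\to\K_{j+1}(B)$ is an isomorphism for all $j\ge0$ \cite{Zh2}. Unitaries in $U_0(p\bB p)$ are limits of unitaries with finite spectrum \cite{Li1}.

(4) Real rank zero passes to products, quotients and hereditary subalgebras, and gives approximate units of projections. Projections and finite systems of matrix units lift from quotients of algebras of real rank zero (see \cite{BP}).
\end{notion}

\begin{notion}\label{prec}
({\bf Strict domination}) Let $p$ be a projection in a $C^*$-algebra $D$. For self-adjoint $a,a'\in pDp$, write $a'>a$ if $a'-a$ is positive and invertible in $pDp$. For self-adjoint $b\in D$, write $a\prec b$ if $T^*bT>a$ for some $T\in Dp$, and call $T$ a \emph{witness}. We pass to matrices over $D$ as needed. By functional calculus,
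$$a\prec b\iff (a+\gamma p)_+\lesssim b_+\ \text{ for some }\gamma>0,$$
where $\lesssim$ is Cuntz subequivalence.
\end{notion}

The next lemma is a form of Zhang's divisibility theorem \cite{Zh2}.

\begin{lemma}\label{div}
Let $B\in\cA$, let $x,z\in V(B)$ with $z\ne0$, and let $n\ge1$. Then $x=ns+t$ for some $s,t\in V(B)$ with $t\le z$ and $t\le s$. In particular, $ns\le x\le 2ns$.
\end{lemma}
\begin{proof}
Assume $x\neq0$, and choose $w\ne0$ with $nw\le z$ and $n^2w\le x$. Write $x-n^2w=\sum_i x_i$ with $x_i\le w$. A common refinement of the decompositions $w=x_i+(w-x_i)$ gives $w=\sum_\alpha w_\alpha$ with each $x_i$ a subsum. Thus $x-n^2w=\sum_\alpha m_\alpha w_\alpha$ with integers $m_\alpha\geq0$. Dividing each $m_\alpha$ by $n$ gives $x-n^2w=ns'+t$ with $t\le nw$. Take $s=s'+nw$.
\end{proof}

\begin{notion}\label{null}
({\bf Null sequences}) Let $z$ be a projection in a $C^*$-algebra of real rank zero, and let $\eps>0$. Write $x\in N(z,\eps)$ if $\|x-xf\|<\eps$ for some projection $f\lesssim z$. Equivalently, $\|x-y\|<\eps$ for some $y$ with $y^*y\lesssim z$. If $x=xp$ for a projection $p$, we can take $f\le p$. These sets are closed under adjoints and under multiplication by contractions, and
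$$N(z,\eps)+N(z',\eps')\subset N(z+z',\eps+\eps').$$

Let $B\in\cA$, and let $R$ be $\bB$ or a matrix algebra over $B$. A bounded sequence $(x_n)$ in $R$ is \emph{null} if, for every non-zero $z\in V(B)$ and every $\eps>0$, we have $x_n\in N(z,\eps)$ for all large $n$. It is \emph{Cauchy} if the same holds for $x_n-x_m$ and all large $n,m$. The null sequences form a closed ideal $\mathcal N$ of $\ell^\infty(R)$. Put
$$R_\infty=\ell^\infty(R)/c_0(R),\qquad J=\mathcal N/c_0(R),\qquad R_\cu=R_\infty/J.$$
Let $\widehat R\subset R_\cu$ be the $C^*$-subalgebra given by the Cauchy sequences. We identify $R$ with the constant sequences. A \emph{reindexing} is a map $\nu:\mathbb N\to\mathbb N$ with $\nu(n)\to\infty$. It induces endomorphisms $\nu^*$ of $R_\infty$ and $R_\cu$, and $\nu^*$ is the identity on $\widehat R$.

A sequence $(g_n)$ in $\K_0(B)$ is \emph{null} if, for every non-zero $z\in V(B)$, we have $-z\le g_n\le z$ for all large $n$. It is then a difference of two null sequences in $V(B)$.
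\end{notion}

\begin{lemma}\label{polar}
Let $p,q\in\bB$ be projections, and let $x\in q\bB p$ satisfy $p-x^*x\in N(z,\eps)$ with $\eps\le1$. Then $[p]\le[q]+z$. If $[p]=[q]$, there is $v$ with $v^*v=p$, $vv^*=q$ and $v-x\in N(z,\eps)$.
\end{lemma}
\begin{proof}
Choose $f\le p$ with $f\lesssim z$ and $\|(p-x^*x)(p-f)\|<\eps$. The polar part of $x(p-f)$ is a partial isometry in $q\bB p$ with initial projection $p-f$, at distance less than $\eps$ from $x(p-f)$. If $[p]=[q]$, extend it by cancellation.
\end{proof}

\begin{notion}\label{proj}
Projections in $R_\cu$ lift to sequences of projections. By Lemma \ref{polar}, unitaries in a corner of $R_\cu$ lift to unitaries in the corresponding corners of $R$.

Two projections $(p_n)$ and $(q_n)$ are equivalent in $R_\cu$ if and only if $([p_n]-[q_n])$ is null. Necessity follows from Lemma \ref{polar}. Conversely, refinement gives null subprojections of $p_n$ and $q_n$ whose removal makes the two classes equal. In particular, matrix algebras over $R_\cu$ have cancellation.

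Let $\kappa:\K_0(A)\to\K_0(B)$ be positive. A homomorphism $\theta:A\to R_\cu$ \emph{has $\K_0$-map $\kappa$} if, for every projection $p$ over $A$, the projection $\theta(p)$ is equivalent to a constant projection of class $\kappa[p]$. For a homomorphism into $R_\infty$, the phrase refers to its composition with the quotient map.
\end{notion}

\begin{notion}\label{traces}
({\bf Traces}) Let $B\in\cA$ and put $\|x\|_2=\sup_{\tau\in T(B)}\tau(x^*x)^{1/2}$. For a free ultrafilter $\omega$, let $B^\omega$ be the quotient of $\ell^\infty(B)$ by the sequences with $\lim_\omega\|x_n\|_2=0$. It has real rank zero, and it is also the uniform tracial ultrapower of the uniform tracial completion of $B$.

By \cite{OA}, a unital, simple, separable, nuclear, infinite-dimensional, stably finite $C^*$-algebra has uniform property $\Gamma$ whenever this ultrapower has real rank zero. (For locally finite nuclear dimension, see also \cite{Va}.) By \cite[Theorem 4.6]{CETW}, the algebra is then uniformly McDuff. Thus, for every $l$, there is a unital homomorphism
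\begin{equation}\label{beta}
\beta:B\otimes M_l\to B^\omega\quad\text{with}\quad\beta(b\otimes1)=b\quad(b\in B).
\end{equation}

Let $\cQ$ be the universal UHF algebra. If $B$ satisfies the UCT, then $B$ is quasidiagonal \cite{TWW}, and $B\otimes\cQ$ has tracial rank zero. Moreover, unital isomorphisms of ordered K-theory between two such algebras $A\otimes\cQ$ and $B\otimes\cQ$ are induced by isomorphisms \cite{Li2,TWW,CGSTW}.

We also use Chebyshev's inequality. If $x\in M_s(B)$ and $\|x\|_2^2<\eta\eps^2/4$, with unnormalized traces, then $x\in N(e,\eps)$ for a projection $e$ with $\sup_\tau\tau(e)<\eta$. One takes $e$ from an approximate unit of $\her((|x|-\eps/2)_+)$.
\end{notion}

\begin{lemma}\label{taf}
Let $A\in\cA$ satisfy the UCT, let $F\subset A$ be finite, and let $\eps,\eta>0$. There are a finite-dimensional subalgebra $A_0\subset A$ and a projection $e\in A\otimes\cK$ such that $\sup_\tau\tau(e)<\eta$ and $F\subset A_0+N(e,\eps)$.
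\end{lemma}
\begin{proof}
Since $A\otimes\cQ$ has tracial rank zero, $F\otimes1$ is arbitrarily close in $\|\cdot\|_2$ to a finite-dimensional subalgebra. After a perturbation, this subalgebra lies in some $A\otimes M_l$. Apply the map \eqref{beta}, which is $\|\cdot\|_2$-contractive, and lift the matrix units to $\ell^\infty(A)$. A suitable coordinate gives $A_0$ with $F$ arbitrarily close to $A_0$ in $\|\cdot\|_2$. Now use Chebyshev's inequality.
\end{proof}

\begin{notion}\label{kk}
({\bf KK-theory}) Let $A$ be separable and nuclear, and let $I$ be separable and stable. A Cuntz pair consists of homomorphisms $\phi,\psi:A\to M(I)$ which agree modulo $I$. Its class is $[\phi,\psi]\in\KK(A,I)$. Kasparov products are written from left to right. Absorption is meant in the non-unital sense. For (K1) and (K2), see \cite[Section 5]{CGSTW}.

(K1) A homomorphism $\phi:A\to M(I)$ is absorbing if and only if the extension it defines is absorbing. In that case every element of $\KK(A,I)$ has the form $[\psi,\phi]$. An absorbing extension whose class vanishes splits.

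(K2) (Kasparov) Let $A$ be unital, and let $\pi:A\to B(\ell^2)$ be faithful and essential, with $1-\pi(1)$ of infinite rank. Then $\pi$ is absorbing as a map into $M(\cK\otimes B)$, for every unital separable $B$.

(K3) (\cite{EK,Ga1}) An extension of $A$ by $I$ is absorbing if its forced unitization $E$ is purely large. This means that, for each $x\in E_+\setminus I$, the algebra $\overline{xIx}$ contains a stable subalgebra which is full in $I$.

(K4) (\cite[Theorem A]{Sz}) If $(\phi,\psi)$ is a Cuntz pair of absorbing homomorphisms and $[\phi,\psi]=0$, there are unitaries $u_n\in1+I$ with $u_n\phi(a)u_n^*\to\psi(a)$ for all $a\in A$.

(K5) If $A$ satisfies the UCT, $Q$ is separable and $\K_*(Q)$ is divisible, then $\KK(A,Q)=\operatorname{Hom}(\K_*(A),\K_*(Q))$.
\end{notion}

\section{The Cuntz semigroup with coefficients}

In this section we show that one Cuntz comparison, with suitable coefficients, produces an approximate intertwiner.

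\begin{notion}\label{pencil}
Fix $m\ge1$ and $0<\delta<1/4$. Put $r=2m+1$, $\delta'=\delta/(2r)$ and $C=C^*(\mathbb F_{4r^2})$. Let $G\in M_r(C)$ be the matrix each of whose entries is half the sum of four generators, every generator being used once. Every contraction is half the sum of four unitaries, obtained by functional calculus from its real and imaginary parts. Hence every contractive $r\times r$ matrix over a unital $C^*$-algebra is the image of $G$ under a homomorphism.

For a tuple $x=(x_1,\dots,x_m)$ of unitaries in a corner $pDp$, put
$$L(x)=\bigoplus_{i=1}^m\frac12\begin{pmatrix}0&x_i\\x_i^*&0\end{pmatrix}\oplus\big(-(m-\delta)p\big)\in M_r(pDp)$$
and
$$X(x)=G^*L(x)G\in M_r(pDp\odot C).$$
\end{notion}

\begin{proposition}\label{kyfan}
Let $p\ne0$, $q$ and $z$ be projections in a $C^*$-algebra $D$. Let $x$ and $y$ be $m$-tuples of unitaries in $pDp$ and $qDq$, respectively. Suppose that
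\begin{equation}\label{hyp}
X(x)-\delta'\prec X(y)\oplus(z\otimes1)
\end{equation}
over $D\otimes_{\max}C$. Then there are $v\in qDp$ and $h\in(pDp)_+$ with $h\lesssim(m+1)z$ such that
\begin{equation}\label{game}
\sum_{i=1}^m\re\mu_i(v^*y_ivx_i^*)-(m-\delta)\mu_0(v^*v)+\sum_{i=0}^m\mu_i(h)>0
\end{equation}
for all states $\mu_0,\dots,\mu_m$ of $pDp$.
\end{proposition}
\begin{proof}
{\bf Step 1: the GNS module.} Let $S$ be the compact convex set of tuples $\mu=(\mu_0,\dots,\mu_m)$ of states. Let $\mathcal E_i$ be the Hilbert $C(S)$-module obtained from $Dp\odot C(S)$ with
$$\langle d\otimes f,d'\otimes f'\rangle(\mu)=\overline{f(\mu)}f'(\mu)\,\mu_i(d^*d'),$$
and put $\xi_i=p\otimes1\in\mathcal E_i$. The algebra $D$ acts on $\mathcal E=\bigoplus_{i=0}^m\mathcal E_i$ on the left, and diagonally on $\mathcal E^r$. Put
$$\zeta=(\xi_1,x_1^*\xi_1,\dots,\xi_m,x_m^*\xi_m,\xi_0)\in\mathcal E^r.$$
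For $v\in qDp$, the value of $\langle v\zeta,L(y)v\zeta\rangle$ at $\mu$ is the sum of the first two terms of \eqref{game}. Also $\langle\zeta,L(x)\zeta\rangle=\delta$ and $\langle\zeta,\zeta\rangle=r$.

{\bf Step 2: the coefficients.} Let $\mathcal H\subset\mathcal E^r$ be the closed submodule generated by $D\zeta$. Regard $\cK(\mathcal H)$ as a subalgebra of $\cK(\mathcal E^r)$. Since $\mathcal H$ is invariant under $D$, this subalgebra is an ideal of the $C^*$-algebra generated by it and $D$. Let $(G_\lambda)$ be a quasicentral approximate unit for this ideal. Then $G_\lambda\zeta\to\zeta$, the range of $G_\lambda$ lies in $\mathcal H$, and the entries of $G_\lambda\in M_r(\mathcal L(\mathcal E))$ asymptotically commute with $D$.

By \ref{pencil}, there are homomorphisms $\rho_\lambda:C\to\mathcal L(\mathcal E)$ with $\rho_\lambda(G)=G_\lambda$ which asymptotically commute with $D$. Thus $d\otimes c\mapsto(d\rho_\lambda(c))_\lambda$ defines a homomorphism from $D\otimes_{\max}C$ to the bounded nets in $\mathcal L(\mathcal E)$ modulo the nets tending to zero.

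{\bf Step 3: a continuous choice.} By \eqref{hyp} and density, there are $T_1\in M_r(qDp\odot C)$ and $T_2\in M_{1,r}(zDp\odot C)$ with
$$T_1^*X(y)T_1+T_2^*T_2\ge X(x)-\delta'.$$
Let $T_{j,\lambda}$ be obtained from $T_j$ by replacing $d\otimes c$ with $d\rho_\lambda(c)$. Put $\eta=qG_\lambda T_{1,\lambda}\zeta\in q\mathcal H$ and $\eta'=T_{2,\lambda}\zeta\in z\mathcal E$. By Step 2, uniformly on $S$,
$$\langle\eta,L(y)\eta\rangle+\langle\eta',\eta'\rangle\ge\langle G_\lambda\zeta,L(x)G_\lambda\zeta\rangle-r\delta'-o(1)=\delta/2-o(1).$$
Fix $\lambda$ for which the left side is strictly positive. Approximate $\eta$ by a finite sum $\sum_jv_j\zeta f_j$ and $\eta'$ by a finite sum $\sum_{i,j}w_{ij}\xi_if_j$, where $v_j\in qDp$, $w_{ij}\in zDp$ and $f_j\in C(S)$. Put
$$v(\mu)=\sum_jf_j(\mu)v_j,\quad w_i(\mu)=\sum_jf_j(\mu)w_{ij},\quad h(\mu)=\sum_{i=0}^mw_i(\mu)^*w_i(\mu).$$
Let $\Phi(\mu',\mu)$ be the left side of \eqref{game} with $v=v(\mu')$ and $h=h(\mu')$. If the approximations are close enough, then $\Phi(\mu,\mu)>0$ for all $\mu\in S$.

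{\bf Step 4: the fixed point.} The function $\Phi$ is continuous on $S\times S$ and affine in its second variable. Ky Fan's minimax inequality \cite{Fan} gives
$$\max_{\mu'}\min_\mu\Phi(\mu',\mu)\ge\min_\mu\Phi(\mu,\mu)>0.$$
Take $v=v(\mu')$ and $h=h(\mu')$ for a maximizing $\mu'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{free}]
If (ii) holds, then $(v_\lambda\otimes1)^*(\psi\otimes\id)(a)(v_\lambda\otimes1)\to(\phi\otimes\id)(a)$ for every $a$, which gives (i).

Assume (i). Let $u_1,\dots,u_m\in A$ be unitaries, and put $x_i=\phi(u_i)$ and $y_i=\psi(u_i)$. Since $C$ is a retract of $C^*(\mathbb F_\infty)$, we have $X(x)_+\lesssim X(y)_+$. So \eqref{hyp} holds with $z=0$, and we obtain \eqref{game} with $h=0$. Then $v\neq0$, and we may assume $\|v\|=1$.

Choose $\mu_0$ with $\mu_0(v^*v)=1$. Each term of the first sum in \eqref{game} is at most one. Hence $\re\mu(v^*y_ivx_i^*)>1-\delta$ for every $i$ and every state $\mu$. It follows that $v^*v\ge(1-\delta)^2$ and $\|y_ivx_i^*-v\|^2\le2\delta$. The polar part of $v$ is an isometry within $\delta$ of $v$. As $\delta$ and the $u_i$ are arbitrary, (ii) holds.
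\end{proof}

\begin{corollary}\label{slack}
In Proposition \ref{kyfan}, assume that $D$ is stable and has real rank zero. Then there is $v\in qDp$ with $\|v\|\le2$ such that $p-v^*v$ and all $y_iv-vx_i$ belong to $N(2(m+1)^2z,2\sqrt\delta)$.
\end{corollary}
\begin{proof}
Take $v$ and $h$ as in \eqref{game}, and put $h'=h+\sum_ix_ihx_i^*\lesssim(m+1)^2z$. Let $S'$ be the set of states of $pDp$ vanishing on $h'$. If $S'$ is empty, then $p\lesssim h'$ and the element $0$ will do.

Otherwise put $t=\max\{\mu(v^*v):\mu(h)=0\}$. For $\mu\in S'$, both $\mu$ and $\mu(x_i\,\cdot\,x_i^*)$ vanish on $h$. So $|\mu(v^*y_ivx_i^*)|\le t$ by the Cauchy--Schwarz inequality. Apply \eqref{game} with a maximizing $\mu_0$ and with $\mu_1,\dots,\mu_m\in S'$. This shows $t>0$, and we rescale so that $t=1$. Put $d_i=y_ivx_i^*-v$. As in the previous proof,
$$(1-\delta)^2\le\mu(v^*v)\le1,\qquad\mu(d_i^*d_i)\le2\delta\qquad(\mu\in S').$$

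Let $g$ run through an approximate unit of projections for $\her(h')$. Cluster points of states supported on $p-g$ lie in $S'$. So for some $g$, the projection $f=p-g$ satisfies $\|f(p-v^*v)f\|<3\delta$ and $\|d_if\|<2\sqrt\delta$ for all $i$. The element $vf$ has the required properties, because
$$p-fv^*vf=f(p-v^*v)f+g,\qquad y_ivfx_i^*-vf=d_if+y_iv(x_i^*g-gx_i^*).\qedhere$$
\end{proof}

\section{Removing the coefficients}

Throughout this section, $B\in\cA$ and $C$ is the full $C^*$-algebra of a finitely generated free group. Let $I_j\subset C$ be the intersection of the kernels of all representations of dimension at most $j$, with $I_0=C$. We first show that perforation in $B$ disappears over $I_j$ for large $j$.

\begin{lemma}\label{large}
Let $e,z\in\bB$ be projections with $ke\le kz$. Then $e\otimes c\lesssim8z\otimes1$ in $\bB\otimes C$ for every positive $c\in I_{2k^2}$.
\end{lemma}
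\begin{proof}
Assume $\|c\|\le1$. It suffices to treat $c'=(c-\eps)_+$ for $0<\eps<1$. Let $W(C)$ be the Cuntz semigroup of positive matrices over $C$. Call a pair $(y,t)$ in $W(C)$ \emph{good} if $ky\le[1]$ and $[c']\le ky+t$.

{\bf Step 1.} We show that for every state $d$ of $(W(C),[1])$ there is a good pair with $d(t)<1/k$.

There is a normalized $2$-quasitrace $\tau$ with $d_\tau(a)=\sup_{\gamma>0}d([(a-\gamma)_+])$ for positive $a$. The quotient $\mathcal M$ of $\ell^\infty(C)$ by the kernel of $\tau_\omega=\lim_\omega\tau$ is a finite $AW^*$-algebra \cite{BH,Ro1,Ha}. Write $\mathcal M=\mathcal M'\oplus\mathcal M''$, where $\mathcal M'$ is the sum of the parts of type $\mathrm I_n$ with $n\le2k^2$. The image of $c$ in $\mathcal M'$ is zero.

By the structure theory of finite $AW^*$-algebras, there is a homomorphism $M_k\to\mathcal M''$ whose unit has complement $q$ in $\mathcal M''$ with $\tau_\omega(q)\le1/(2k)$. Indeed, we can take $q=0$ in the continuous part, and $q$ of rank less than $k$ in each part of type $\mathrm I_n$ with $n>2k^2$. Lift this homomorphism to completely positive contractive order zero maps $\varphi_n:M_k\to C$, and put $h_n=c^{1/2}(1-\varphi_n(1))c^{1/2}$. The pair
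$$y=[\varphi_n(e_{11})],\qquad t=[(h_n-\eps)_+]$$
is good. Let $f:[0,1]\to[0,1]$ be continuous, with $f(0)=0$ and $f=1$ on $[\eps/2,1]$. Then $d(t)\le\tau(f(h_n))$. The sequence $(h_n)$ represents $c^{1/2}qc^{1/2}$, so $\lim_\omega\tau(f(h_n))\le\tau_\omega(q)<1/k$. A suitable $n$ proves the claim.

{\bf Step 2.} The states form a compact convex set. By the Hahn--Banach theorem, there are good pairs $(y_j,t_j)$, $1\le j\le M$, possibly with repetitions, such that $d(k\sum_jt_j)<M$ for every state $d$. Hence $lk\sum_jt_j\le lM[1]$ for some $l\ge1$ \cite[Proposition 2.1]{OPR}. Repeating each pair $lk$ times, we may assume that $k$ divides $M$ and
$$\sum_{j=1}^Mt_j\le(M/k)[1].$$

{\bf Step 3.} By Lemma \ref{div}, choose $w\in V(B)$ with $Mw\le z\le2Mw$. Then $ke\le M\cdot2kw$. By refinement, the $i$th copy of $e$ can be written as $\sum_{j=1}^Me_{ij}$ with $\sum_{i=1}^ke_{ij}\le2kw$ for each $j$. Refine these $k$ decompositions of $e$ simultaneously. We obtain $e=\sum_\alpha e_\alpha$ and integers $m_{\alpha j}\ge0$ such that
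$$\sum_jm_{\alpha j}=k,\qquad\sum_\alpha m_{\alpha j}e_\alpha\le2kw.$$
Choose $s_\alpha$ with $ks_\alpha\le e_\alpha\le2ks_\alpha$, and put $e_j'=2\sum_\alpha m_{\alpha j}s_\alpha$. Then $e\le\sum_je_j'$ and $ke_j'\le4kw$. In $\Cu(B\otimes C)$ we get
\begin{align*}
e\otimes[c']&\le\sum_j ke_j'\otimes y_j+\sum_je_j'\otimes t_j\\
&\le\sum_j4w\otimes ky_j+4kw\otimes\sum_jt_j\le8Mw\otimes[1]\le8z\otimes[1].\qedhere
\end{align*}
\end{proof}

To handle the representations of small dimension, we show that spaces of witnesses are contractible.

\begin{lemma}\label{contract}
Let $p,q,z\in\bB$ be projections with $0\ne z\le q$. Let $a\in p\bB p$ be self-adjoint, and let $b\in q\bB q$ be positive with $bz=0$. If $a\prec b$, then the open set
$$\cU(a,b+z)=\{T\in q\bB p:T^*(b+z)T>a\}$$
is contractible.
\end{lemma}
\begin{proof}
An open subset of a Banach space is contractible if it is weakly contractible. The set is non-empty, since $T_0^*bT_0>a$ for some $T_0$. Consider a map from a sphere into it.

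By real rank zero, choose an invertible self-adjoint $a'\ge a$ close to $a$, and a projection $g\in\her(b)$ such that $b'=b^{1/2}gb^{1/2}\le b$ is close to $b$. We can arrange that $T_0^*b'T_0>a'$ and that the sphere maps into $\cU(a',b'+z)\subset\cU(a,b+z)$. Let $f$ be the positive spectral projection of $a'$. Then $f\lesssim g$.

For $t\in[0,1]$ put $S_t=f+t(p-f)$. If $T\in\cU(a',b'+z)$, then
$$(TS_t)^*(b'+z)TS_t-a'=S_t\big(T^*(b'+z)T-a'\big)S_t+(1-t^2)|a'|(p-f)>0.$$
So we can deform the sphere into $q\bB f$. Since we may multiply by large scalars, it is enough to contract it within
$$\{T\in q\bB f:T^*(b'+z)T\text{ is invertible in }f\bB f\}.$$
The element $gbg$ is invertible in $g\bB g$, so $T\mapsto(gb^{1/2}+z)T$ is a linear surjection onto $(g+z)\bB f$. By this and polar decomposition, the last set is homotopy equivalent to the space of isometries from $f$ into $g+z$.

By cancellation, the unitary group of $(g+z)\bB(g+z)$ acts transitively on this space. The stabilizer is the unitary group of a non-zero corner. By \ref{class}(3), the homogeneous space is weakly contractible.
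\end{proof}

\begin{notion}\label{select}
({\bf Selections}) Let $Y$ be a finite-dimensional compact metrizable space, and let $Z$ be a Banach space. If an open subset of $Y\times Z$ has non-empty contractible fibres over $Y$, then it admits a continuous section \cite{Us}.

We need two variants. The same holds for an open subset of a locally trivial Banach bundle: take $Z$ to be the space of sections, and pull back by the evaluation maps. Also, a continuous section given over a closed set $Y_0\subset Y$ can be extended. To see this, replace the fibres over $Y_0$ by small balls around the given values. The set remains open. Select a section, and correct it near $Y_0$ by linear interpolation.
\end{notion}

\begin{theorem}\label{remove}
Let $p,q,e,z\in\bB$ be projections with $z\ne0$ and $ke\le kz$. Let $a\in p\bB p\otimes C$ and $b\in q\bB q\otimes C$ be self-adjoint. Suppose that

{\rm (i)} $a\prec b\oplus(e\otimes1)$;

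{\rm (ii)} $(\id\otimes\rho)(a)\prec(\id\otimes\rho)(b)$ for every representation $\rho$ of $C$ of dimension at most $2k^2$.

\noindent Then $a\prec b\oplus(9z\otimes1)$.
\end{theorem}
\begin{proof}
We may assume that $b\ge0$ and that $q,z,e$ are mutually orthogonal. We write $e,z$ for $e\otimes1,z\otimes1$. Here a witness means an element $T\in(q+z+e)\bB p\otimes C$ with $T^*(b+z+e)T>a$. We prove by induction on $j\le2k^2$ that there is a witness with $eT\in\bB\otimes I_j$. The case $j=0$ follows from (i).

Suppose that $eT\in\bB\otimes I_{j-1}$. The algebra $I_{j-1}/I_j$ is $j$-homogeneous, so it is the section algebra of a locally trivial $M_j$-bundle over its spectrum $\Omega$. The locally compact space $\Omega$ is finite-dimensional, being the quotient of an open subset of a power of $U(j)$ by a free action of $PU(j)$. After a small perturbation, $eT$ vanishes outside a compact subset of $\Omega$. Let $Y$ be a compact neighbourhood of this subset.

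For $x\in Y$, let $\cU_x$ be the set of witnesses in the fibre at $x$, and let $\cU_x^0$ consist of those $S\in\cU_x$ with $eS=0$. Both sets are contractible, by (ii) and Lemma \ref{contract}. By \ref{select}, there is a section $S(x)\in\cU_x^0$ which agrees with $T$ on $\partial Y$. Applying \ref{select} to $Y\times[0,1]$, we join $T|_Y$ to $S$ through sections of $(\cU_x)$, without changing the values on $\partial Y$.

The difference between this homotopy and $T$ is a path in $\bB\otimes(I_{j-1}/I_j)$ starting at zero. Lift it to $\bB\otimes I_{j-1}$ and add $T$. We obtain a path $T(t)$ such that $T(0)=T$, each $T(t)$ is a witness modulo $\bB\otimes I_j$, and $eT(1)\in\bB\otimes I_j$. The middle assertion can be checked in irreducible representations, each of which factors through $\bB\otimes C/I_{j-1}$ or through a fibre over $\Omega$. We may assume that the path is piecewise linear, say $T(t)=\sum_lg_l(t)T(t_l)$.

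Let $(u_n)$ be a quasicentral approximate unit of $I_j$ in $C$, and put
$$T_n=\sum_l\big(1\otimes g_l(1-u_n)\big)T(t_l).$$
Then $T_n\equiv T(1)$ modulo $\bB\otimes I_j$. The formula $g\otimes y\mapsto((1\otimes g(1-u_n))y)_n$ defines a homomorphism
$$C[0,1]\otimes\bB\otimes C\to(\bB\otimes C)_\infty$$
which annihilates $C_0(0,1]\otimes\bB\otimes I_j$. The path $T(\cdot)$ is a witness modulo this ideal. Hence $T_n$ is a witness for large $n$, which completes the induction.

Take $j=2k^2$. After a further perturbation, $eT=(e\otimes c^{1/2})T'$ with $c\in I_j$ positive. Thus $a\prec(b+z)\oplus(e\otimes c)$, and Lemma \ref{large} finishes the proof.
\end{proof}

\section{Classification modulo null sequences}

We now combine the last two sections. The result is a comparison theorem for homomorphisms.

\begin{theorem}\label{compare}
Let $A,B\in\cA$, and let $\sigma,\sigma':A\to\bB_\cu$ be homomorphisms. Suppose that

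{\rm (a)} $\sigma(P)\lesssim\sigma'(P)$ for every projection $P$ over $A$;

{\rm (b)} for every finite $F\subset A$ and all $\eps,\eta>0$, there are $v\in\bB_\cu$ and a projection $e\in\bB$ with $\sup_\tau\tau(e)<\eta$ such that $v^*\sigma'(a)v-\sigma(a)\in N(e,\eps)$ for $a\in F$.

\noindent Then there is $v\in\bB_\cu$ with $v^*v=\sigma(1)$ and $\sigma'(a)v=v\sigma(a)$ for all $a\in A$.
\end{theorem}
\begin{proof}
Fix unitaries $u_1,\dots,u_m\in A$, a number $0<\delta<1/4$ and a non-zero projection $z\in\bB$. Use the notation of \ref{pencil}. Lift $\sigma(1)$ and $\sigma'(1)$ to projections $(p_n)$ and $(q_n)$. Lift $\sigma(u)$ and $\sigma'(u)$ to tuples of unitaries $x^{(n)}$ and $y^{(n)}$ in the corresponding corners.

{\bf Step 1: lifting inequalities.} Let $C'$ be a unital $C^*$-algebra. Let $a,b,T\in\ell^\infty(\bB)\odot C'$, where $a,b$ are self-adjoint, $a$ lies in the corner of $(p_n)\otimes1$, and $T=T((p_n)\otimes1)$. Suppose that $T^*bT>a$ in $\bB_\cu\otimes_{\max}C'$. The maximal tensor product is exact, and the corner of $\mathcal N$ has an approximate unit of projections. So there are $\gamma,K>0$ and a null sequence of projections $f_n\le p_n$ such that
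\begin{equation}\label{lifted}
T_n^*b_nT_n+Kf_n\otimes1\ge a_n+\gamma\qquad(n\in\mathbb N).
\end{equation}

{\bf Step 2: traces.} Write $X=X(u)=\sum_{a\in F}a\otimes c_a$, where $F$ consists of $1$ and the real and imaginary parts of the $u_i$, and each $c_a\in M_r(C)$ is self-adjoint. Apply (b) with
$$2\eps\sum_a\|c_a\|<\delta',\qquad r|F|\eta<\min_\tau\tau(z).$$
We may assume $v=\sigma'(1)v\sigma(1)$. Put $d_a=v^*\sigma'(a)v-\sigma(a)$. There are projections $f_a\le\sigma(1)$ with $f_a\lesssim e$ and $\|d_a-f_ad_af_a\|<2\eps$. For large $K$, therefore,
$$(v\otimes1)^*\sigma'(X)(v\otimes1)+K\sum_{a\in F}f_a\otimes1_{M_r(C)}>\sigma(X)-\delta'.$$
Put $e'=r|F|e$. By Step 1, for all large $n$,
\begin{equation}\label{first}
X(x^{(n)})-\delta'\prec X(y^{(n)})\oplus(z\otimes1)\oplus(e'\otimes1).
\end{equation}
By \ref{class}(2), there is $k$ with $ke'\le kz$. Note that $k$ does not depend on $n$.

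{\bf Step 3: the order.} Let $\rho$ be a representation of $C$ of dimension $j\le2k^2$, and write $X_\rho$ for $(\id\otimes\rho)X$. By real rank zero, there is a projection $P\in M_{rj}(A)$ with $(X_\rho-\delta'/2)_+\lesssim P\lesssim(X_\rho)_+$. Hence (a) gives $\sigma(X_\rho)-\delta'\prec\sigma'(X_\rho)$. By Step 1, for all large $n$,
\begin{equation}\label{second}
X_\rho(x^{(n)})-\delta'\prec X_\rho(y^{(n)})\oplus(z\otimes1_j).
\end{equation}
In \eqref{lifted} the $T_n$ are bounded and $\gamma$ is fixed. So the same witnesses work for all representations in a neighbourhood of $\rho$. The representations of dimension at most $2k^2$ form a compact space. Thus, for large $n$, \eqref{second} holds for all of them at once.

{\bf Step 4.} By \eqref{first}, \eqref{second} and Theorem \ref{remove},
$$X(x^{(n)})-\delta'\prec X(y^{(n)})\oplus(10z\otimes1)$$
for all large $n$. Corollary \ref{slack} gives $v_n\in q_n\bB p_n$ with $\|v_n\|\le2$ such that $p_n-v_n^*v_n$ and all $y^{(n)}_iv_n-v_nx^{(n)}_i$ lie in $N(20(m+1)^2z,2\sqrt\delta)$. (If $p_n=0$, take $v_n=0$.) Let the $u_i$ run through a dense sequence of unitaries, and let $\delta$ and $(m+1)^2z$ tend to zero. A diagonal argument gives $v$.
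\end{proof}

From now on, $R=M_2(B)$ unless stated otherwise, and $B$ is identified with the upper left corner of $R$.

\begin{corollary}\label{unique}
Let $A,B\in\cA$, with $A$ satisfying the UCT. Let $\kappa:\K_0(A)\to\K_0(B)$ be positive with $\kappa[1_A]=[1_B]$. Then any two homomorphisms $\theta,\theta':A\to R_\cu$ with $\K_0$-map $\kappa$ are unitarily equivalent.
\end{corollary}
\begin{proof}
Condition (a) of Theorem \ref{compare} is clear. For (b), take $A_0$ and $e$ from Lemma \ref{taf}. Corresponding minimal projections in $\theta(A_0)$ and $\theta'(A_0)$ are equivalent. So there is a partial isometry $v$ with $v^*\theta'(a)v=\theta(a)$ for $a\in A_0$. Then $v^*\theta'(a)v-\theta(a)\in N(2\kappa[e],2\eps)$ for $a\in F$. For each $\tau\in T(B)$, the state $\tau\circ\kappa$ comes from a trace on $A$, so $\tau(\kappa[e])<\eta$. Thus (b) holds.

The theorem gives an intertwining partial isometry from $\theta(1)$ into $\theta'(1)$. By \ref{proj}, it is onto $\theta'(1)$ and extends to a unitary in $R_\cu$.
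\end{proof}

\begin{proposition}\label{exist}
Let $A,B\in\cA$ satisfy the UCT. Let $\kappa\in\KK(A,B)$ induce an isomorphism on $\K_*$ which is a unital order isomorphism $\kappa_0$ on $\K_0$. Then there is a homomorphism $\theta:A\to R_\cu$ with $\K_0$-map $\kappa_0$.
\end{proposition}
\begin{proof}
Let $\pi:A\to B(\ell^2)\subset M(\bB)$ be as in (K2), and choose $\pi'$ with $[\pi',\pi]=\kappa$. Since $A$ is quasidiagonal, there are finite-rank projections $P_n\nearrow1$ in $B(\ell^2)$ which asymptotically commute with $\pi(A)$. The map $x\mapsto(P_nxP_n)_n$ is a homomorphism $\pi(A)+\bB\to\bB_\infty$, and it is the constant embedding on $\bB$. Let $\sigma,\sigma':A\to\bB_\cu$ be obtained by composing it with $\pi,\pi'$. For every projection $P$ over $A$ and suitable lifts, we have
\begin{equation}\label{index}
[\sigma'(P)_n]-[\sigma(P)_n]=\kappa_0[P]\ge0\qquad\text{for large }n.
\end{equation}
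This gives condition (a) of Theorem \ref{compare}.

We verify (b). By \ref{traces}, there is a homomorphism $\theta_1:A\to A\otimes\cQ\cong B\otimes\cQ$ which agrees on K-theory with the image of $\kappa$ in $\KK(A,B\otimes\cQ)$. By (K5), the two KK-classes are equal. Let $g\in\cK$ be a rank one projection orthogonal to $\pi(1)$. Over $\bB\otimes\cQ$, the maps $\pi'$ and $\pi+g\otimes\theta_1$ are absorbing, and they form a Cuntz pair of class zero. Apply (K4) and multiply the resulting unitary by $\pi(1)$. After an approximation, we obtain $s,l$ and $y\in M_s(B)\otimes M_l$ such that $V=\pi(1)+y$ satisfies
$$\|V^*\pi'(a)V-\pi(a)\|<\eps/2\qquad(a\in F).$$

Let $\beta$ be as in \eqref{beta}. Choose a bounded sequence $(y_i)$ in $M_s(B)$ representing $(\id\otimes\beta)(y)$, and put
$$V_i=\pi(1)+y_i,\qquad d_{a,i}=V_i^*\pi'(a)V_i-\pi(a)\in\bB.$$
For some $s'$ independent of $i$, every $d_{a,i}$ with $a\in F$ is within $\eps/4$ of its compression to $M_{s'}(B)$. The map $\id\otimes\beta$ fixes $\bB$ and commutes with multiplication by $B(\ell^2)$. So these compressions represent an element of $M_{s'}(B^\omega)$ of norm less than $\eps/2$. Each is therefore the sum of a term of norm at most $\eps/2$ and a term whose $\|\cdot\|_2$-norm tends to zero along $\omega$. By Chebyshev's inequality, there are $i$ and a projection $e$ with $\sup_\tau\tau(e)<\eta$ such that $d_{a,i}\in N(e,\eps)$ for all $a\in F$. For $v=(P_nV_iP_n)_n$ we have $v^*\sigma'(a)v-\sigma(a)=d_{a,i}$. This proves (b).

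Now let $v$ be given by Theorem \ref{compare}. The projection $vv^*$ commutes with $\sigma'(A)$, so $\theta(a)=\sigma'(a)(\sigma'(1)-vv^*)$ is a homomorphism. By \eqref{index} and \ref{proj}, it has $\K_0$-map $\kappa_0$. In particular $\theta(1)\sim1_B$, and we can conjugate $\theta$ into $R_\cu$.
\end{proof}

\section{Lifting homomorphisms}

In this section we pass from $R_\cu$ to $R$. We first move a homomorphism into $\widehat R$, where reindexing acts trivially, and then lift it with a prescribed KK-class.

\begin{lemma}\label{ktheory}
Let $B\in\cA$. The groups $\K_1(R_\cu)$ and $\K_1(\widehat R)$ vanish, the groups $\K_0(R_\cu)$ and $\K_0(\widehat R)$ are divisible, and $\K_0(\widehat R)\to\K_0(R_\cu)$ is injective.
\end{lemma}
\begin{proof}
We allow $R$ to be any matrix algebra over $B$. Divisibility of $\K_0(R_\cu)$ follows from Lemma \ref{div} and \ref{proj}. A unitary in $R_\cu$ lifts to unitaries $u_n$. Multiplying by unitaries supported in corners of class at most $z_n$, we may assume $u_n\in U_0(R)$. By \ref{class}(3), $\|u_n-e^{ih_n}\|<1$ for some self-adjoint $h_n$ of norm at most $\pi$. Hence $\K_1(R_\cu)=0$.

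Every lift of an element of $\widehat R$ is Cauchy, and we may pass to subsequences without changing the element. Put $\eps_n=2^{-n}/10$.

\emph{Injectivity.} Let $p,q\in\widehat R$ be projections with the same class in $\K_0(R_\cu)$. By \ref{proj}, we can choose lifts with $[p_n]=[q_n]$. We may assume that $p_{n+1}-p_n$ and $q_{n+1}-q_n$ lie in $N(z_n,\eps_n)$. Given a partial isometry $v_n$ from $p_n$ onto $q_n$, put $x=q_{n+1}v_np_{n+1}$. Then
$$x-v_n\in N(2z_n,2\eps_n),\qquad p_{n+1}-x^*x\in N(5z_n,5\eps_n).$$
Lemma \ref{polar} gives $v_{n+1}$ from $p_{n+1}$ onto $q_{n+1}$ with $v_{n+1}-v_n\in N(7z_n,7\eps_n)$. The sequence $(v_n)$ is Cauchy, so $p\sim q$ in $\widehat R$.

\emph{Divisibility.} Let $c_n\in V(B)$ satisfy $c_n\le Kz_n$ for a constant $K$. The partial sums of orthogonal projections of these classes can be placed in one matrix algebra. They form a Cauchy sequence and define a class $\sum c_n\in\K_0(\widehat R)$. For a projection $p\in\widehat R$, we may assume by Lemma \ref{polar} that $[p_{n+1}]-[p_n]=b_n-a_n$ with $0\le a_n,b_n\le2z_n$. By injectivity, $[p]=[p_1]+\sum b_n-\sum a_n$. So it suffices to divide a class $\sum c_n$ by a given $l$. Put $t_0=0$, and use Lemma \ref{div} to write $c_n+t_{n-1}=ls_n+t_n$ with $t_n\le z_{n+1}$. Then $s_n\le(K+1)z_n$ and $\sum c_n=l\sum s_n$.

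\emph{Vanishing of $\K_1$.} Let $u\in\widehat R$ be unitary, with lifts $u_n\in U_0(R)$. Choose increasing finite sets $\Lambda_n\subset[-\pi,\pi]$ with $\Lambda_n$ being $\eps_n$-dense. We may assume that $x_n=u_{n+1}u_n^*$ satisfies $\|(x_n-1)(1-f_n)\|<\eps_n$, where $f_n$ is a projection with $|\Lambda_n|f_n\le z_n$ in $V(B)$. We construct self-adjoint $h_n$ with spectrum in $\Lambda_n$, starting with $\|u_1-e^{ih_1}\|<2\eps_1$.

Given $h_n$, choose a projection in $\her(ef_ne)$ for each minimal spectral projection $e$ of $h_n$, far out in an approximate unit, and let $g$ be the sum of these projections. Then $g$ commutes with $h_n$, $g\lesssim z_n$, and $\|(x_n-1)(1-g)\|<\eps_n$. So $x_n$ is within $4\eps_n$ of a unitary $1-g+w$ with $w\in U(gRg)$. The unitary $we^{ih_n}$ of $gRg$ has trivial $\K_1$-class. Hence it is within $2\eps_n$ of $ge^{ih'}$ for some $h'\in gRg$ with spectrum in $\Lambda_{n+1}$. Put $h_{n+1}=(1-g)h_n+h'$. Then
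$$\|u_{n+1}-e^{ih_{n+1}}\|\le\|u_n-e^{ih_n}\|+6\eps_n.$$
The sequence $(h_n)$ is Cauchy and defines $h\in\widehat R$ with $\|u-e^{ih}\|<1$. Thus $[u]=0$.
\end{proof}

\begin{lemma}\label{reindex}
Let $A$ be separable.

{\rm (i)} Approximately unitarily equivalent homomorphisms $A\to R_\infty$ are unitarily equivalent. If $\phi:A\to R_\infty$ is unitarily equivalent to $\nu^*\phi$ for every reindexing $\nu$, then it is unitarily equivalent to a homomorphism into $R$.

{\rm (ii)} If $\theta:A\to R_\cu$ is unitarily equivalent to $\nu^*\theta$ for every reindexing $\nu$, then it is unitarily equivalent to a homomorphism into $\widehat R$.
\end{lemma}
\begin{proof}
Part (i) is in \cite[Section 4]{Ga2}, and the same argument gives (ii). Choose lifts $(\theta_n(a))$ and increasing finite sets $F_k\subset A$ with dense union. For each $k$ and all large $n,n'$, there is a unitary $u\in R$ with
$$u\theta_{n'}(a)u^*-\theta_n(a)\in N(z_k,2^{-k})\qquad(a\in F_k).$$
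Otherwise two reindexings of $\theta$ would be inequivalent. So we can choose $n_1<n_2<\cdots$ and unitaries $u_k$ which satisfy this for $(n,n')=(n_k,n_{k+1})$. The sequence $\Ad(u_1\cdots u_{k-1})\theta_{n_k}(a)$ is Cauchy for a dense set of $a$, hence for all $a$. It defines a unitary conjugate of a reindexing of $\theta$.
\end{proof}

\begin{notion}\label{adm}
({\bf Separable subalgebras}) Let $\mathfrak E$ be either $R_\infty$ or the preimage of $\widehat R$ in $R_\infty$. Let $E\subset\mathfrak E$ be a separable $C^*$-subalgebra containing $R$. Put $I=E\cap J$ and $Q=E/I$, with quotient map $\varpi$. Call $E$ \emph{admissible} if

(1) $I$ is non-zero and has real rank zero, and projections in $Q$ lift to projections in $E$;

(2) a projection in $I$ which is subequivalent in $R_\infty$ to a projection of $E$ is so in $E$;

(3) $\K_1(Q)=0$, $\K_0(Q)$ is divisible, and $\K_0(Q)\to\K_0(R_\cu)$ is injective.

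By Lemma \ref{ktheory}, $\mathfrak E$ itself has these properties. The usual closing-off argument \cite[II.8.5]{Bl} shows that every separable subset of $\mathfrak E$ lies in an admissible subalgebra. By (2), each projection $f\in I$ satisfies $f\lesssim1-f$ in $E$. So $I$ is stable \cite{HR}.
\end{notion}

\begin{lemma}\label{lift}
Let $A,B\in\cA$, and let $E$ be admissible. Let $\theta:A\to Q$ have $\K_0$-map $\kappa$, where $\kappa$ is positive and $\kappa[1_A]=[1_B]$.

{\rm (i)} If $\phi:A\to E$ lifts $\theta$ and $\gamma\in\KK(A,I)$, there is a lift $\psi$ of $\theta$ with $[\psi,\phi]=\gamma$.

{\rm (ii)} If $\phi$ and $\psi$ lift $\theta$ and $[\psi,\phi]=0$, then they are approximately unitarily equivalent.

{\rm (iii)} If $\xi\in\KK(A,E)$ and $\xi\cdot[\varpi]=[\theta]$, then $\theta$ has a lift of class $\xi$.
\end{lemma}
\begin{proof}
We show that the extension of $A$ by $I$ defined by $\theta$ is absorbing. Its forced unitization is $E'=\varpi^{-1}(\theta(A)+\mathbb C1)$.

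Let $x\in E'_+\setminus I$. Then $\varpi(x)$ Cuntz dominates either $1-\theta(1)$ or $\theta(p)$ for a non-zero projection $p\in A$. Lift this projection to a projection $P\in E'$, and choose $c\in E'$ with $c^*xc-P\in PIP$. There is a projection $g\in PIP$ with $\|(P-g)(c^*xc-P)(P-g)\|<1$, so $P-g\lesssim x$ in $E'$.

The classes $[P_n-g_n]$ differ from a constant non-zero element of $V(B)$ by a null sequence. Hence they eventually dominate a fixed non-zero element, and $P-g$ dominates every projection of $J$. By \ref{adm}(2), every projection of $I$ is equivalent to a projection $f\in\overline{xIx}$. We can repeat the argument with $(1-f)x(1-f)$. Thus $\overline{xIx}$ contains mutually orthogonal projections among which each member of an approximate unit of $I$ occurs infinitely often, up to equivalence. The resulting matrix units generate a stable subalgebra which is full in $I$. By (K3), the extension is absorbing.

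Parts (i) and (ii) now follow from (K1) and (K4). For (iii), $\KK(A,-)$ is half exact because $A$ is nuclear. The class of the extension is the boundary of $[\theta]=\xi\cdot[\varpi]$, so it vanishes. By (K1), $\theta$ has a lift $\phi$. The class $\xi-[\phi]$ comes from $\KK(A,I)$, and we apply (i).
\end{proof}

\begin{theorem}\label{hom}
Let $A$, $B$ and $\kappa$ be as in Proposition \ref{exist}. There is a unital homomorphism $A\to B$ which agrees with $\kappa$ on K-theory.
\end{theorem}
\begin{proof}
Take $\theta$ from Proposition \ref{exist}. All its reindexings have $\K_0$-map $\kappa_0$. By Corollary \ref{unique} and Lemma \ref{reindex}(ii), we may assume $\theta(A)\subset\widehat R$.

Choose an admissible subalgebra $E$ of the preimage of $\widehat R$ with $\theta(A)\subset Q$, and let $\iota:B\to E$ be the constant embedding. By \ref{adm}(3) and (K5), $[\theta]=\kappa\cdot[\iota]\cdot[\varpi]$. So $\theta$ has a lift $\phi:A\to E$ with $[\phi]=\kappa\cdot[\iota]$.

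Let $\nu$ be a reindexing. Choose an admissible $E_1\subset R_\infty$ containing $E$ and $\nu^*E$. The inclusion $j:E\to E_1$ and the map $\nu^*|_E$ agree modulo $J$, so they form a Cuntz pair. Since $\nu^*\iota=\iota$,
$$[\phi,\nu^*\phi]=[\phi]\cdot[j,\nu^*]=\kappa\cdot[\iota,\nu^*\iota]=0\qquad\text{in }\KK(A,E_1\cap J).$$
By Lemmas \ref{lift}(ii) and \ref{reindex}(i), $\phi$ is unitarily equivalent to a homomorphism $A\to R$. This homomorphism agrees with $\kappa$ on K-theory, because $\K_*(R)\to\K_*(R_\infty)$ is injective. By cancellation, it is conjugate to a unital homomorphism into $B$.
\end{proof}

\section{Recovering the algebra}

It remains to invert the homomorphism of Theorem \ref{hom}. The following lemma says that the unitary in Corollary \ref{unique} does not affect KK-classes.

\begin{lemma}\label{bott}
Let $A,B\in\cA$, with $A$ satisfying the UCT, and let $E\subset R_\infty$ be admissible. Let $\chi:A\to E$ have $\K_0$-map $\kappa$, a unital order isomorphism. If a unitary $w\in E$ commutes with $\chi(A)$ modulo $I$, then $[\Ad(w)\chi,\chi]=0$ in $\KK(A,I)$.
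\end{lemma}
\begin{proof}
Put $\theta=\varpi\chi$. Let $W_t\in M_2(E)$ be the usual rotation path from $1$ to $w\oplus w^*$. Its entries are polynomials in $w$ and $w^*$. The path $\Ad(W_t)(\chi\oplus0)$ joins $\chi\oplus0$ to $\Ad(w)\chi\oplus0$. Modulo $I$ it is a loop
$$a\longmapsto P(t,\varpi(w))\,(\theta(a)\oplus\theta(a)),$$
where $P\in M_2(C(\mathbb T^2))$ is a fixed projection. By the mapping cone description of the boundary map, $[\Ad(w)\chi,\chi]$ is, up to sign, the boundary of the reduced class of this loop in $\KK(A,SQ)$. By \ref{adm}(3) and (K5), this reduced class is determined by the induced map $b:\K_1(A)\to\K_0(Q)$. We show that $b=0$.

Let $x\in\K_1(A)$, and let $p\in A$ be a non-zero projection. Write $x=[u]$ with $u\in U(pAp)$. The commuting unitaries $\theta(u)$ and $\varpi(w)\theta(p)$ define a homomorphism $C(\mathbb T^2)\to\theta(p)Q\theta(p)$. It maps a fixed element of $\K_0(C(\mathbb T^2))$ to $b(x)$. Hence, for a universal constant $l$,
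$$-l[\theta(p)]\le b(x)\le l[\theta(p)].$$
Since $\kappa$ is an order isomorphism, $l\kappa[p]$ can be made smaller than any non-zero element of $V(B)$. So the image of $b(x)$ in $\K_0(R_\cu)$ is given by a null sequence. By \ref{proj} and \ref{adm}(3), $b(x)=0$.
\end{proof}

Below, $\approx$ denotes approximate unitary equivalence.

\begin{lemma}\label{cancel}
Let $A,B,D\in\cA$ satisfy the UCT. Let $\phi:A\to B$ be a unital homomorphism inducing an isomorphism of ordered K-theory. Let $\psi,\psi':B\to M_2(D)_\infty$ have the same $\K_0$-map, a unital order isomorphism $\K_0(B)\to\K_0(D)$. If $\psi\phi\approx\psi'\phi$, then $\psi\approx\psi'$.
\end{lemma}
\begin{proof}
By Lemma \ref{reindex}(i), we may assume $\psi\phi=\psi'\phi=:\chi$. By Corollary \ref{unique}, there is a unitary $w\in M_2(D)_\infty$ with $\Ad(w)\psi'\equiv\psi$ modulo $J$. Then $w$ commutes with $\chi(A)$ modulo $J$. Work in an admissible subalgebra containing $w$, $\psi(B)$ and $\psi'(B)$. By Lemma \ref{bott},
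$$[\phi]\cdot[\Ad(w)\psi',\psi]=[\Ad(w)\chi,\chi]=0.$$
By the UCT, $[\phi]$ is a KK-equivalence. So $[\Ad(w)\psi',\psi]=0$, and Lemma \ref{lift}(ii) applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Suppose an isomorphism of the invariants is given. An algebra as in the theorem is finite-dimensional exactly when its positive cone has a minimal non-zero element. In that case $A$ and $B$ are matrix algebras of the same size. So assume $A,B\in\cA$.

By the UCT and Theorem \ref{hom}, the given isomorphism and its inverse are induced by unital homomorphisms $\phi:A\to B$ and $\psi_0:B\to A$. Now let $R=M_2(A)$, and let $\iota:A\to R_\infty$ be the constant corner embedding. By Corollary \ref{unique}, some unitary conjugate $\psi_1:B\to R_\infty$ of $\iota\psi_0$ satisfies $\psi_1\phi\equiv\iota$ modulo $J$.

Choose an admissible $E$ containing $\psi_1(B)$. By Lemma \ref{lift}(i), there is $\psi_2:B\to E$ with $\psi_2\equiv\psi_1$ modulo $I$ and
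$$[\psi_2,\psi_1]=[\phi]^{-1}\cdot[\iota,\psi_1\phi]\in\KK(B,I).$$
Then $[\psi_2\phi,\iota]=[\psi_2\phi,\psi_1\phi]+[\psi_1\phi,\iota]=0$. By Lemma \ref{lift}(ii), $\psi_2\phi\approx\iota$.

For every reindexing $\nu$, we have $(\nu^*\psi_2)\phi\approx\iota\approx\psi_2\phi$. So $\nu^*\psi_2\approx\psi_2$ by Lemma \ref{cancel}. By Lemma \ref{reindex}(i) and cancellation, $\psi_2$ is unitarily equivalent to a unital homomorphism $\psi:B\to A$. It satisfies $\psi\phi\approx\id_A$ in $M_2(A)$, and hence in $A$, since both maps have unit $1_A$.

It follows that $(\phi\psi)\phi\approx\phi$ and $\K_0(\phi\psi)=\id$. Lemma \ref{cancel} with $D=B$ gives $\phi\psi\approx\id_B$. By Elliott's intertwining argument \cite[Corollary 2.3.4]{Ro2}, $\phi$ is approximately unitarily equivalent to an isomorphism. This isomorphism induces the given map on K-theory.
\end{proof}

\begin{corollary}\label{nonunital}
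Let $A$ and $B$ be simple, separable, nuclear $C^*$-algebras of real rank zero and stable rank one which satisfy the UCT. Let $\Sigma(A)\subset\K_0^+(A)$ be the set of classes of projections in $A$. Then $A\cong B$ if and only if
$$(\K_0(A),\K_0^+(A),\Sigma(A),\K_1(A))\cong(\K_0(B),\K_0^+(B),\Sigma(B),\K_1(B)).$$
\end{corollary}
\begin{proof}
Choose non-zero projections $p\in A$ and $q\in B$ whose classes correspond. Theorem \ref{main} gives $pAp\cong qBq$, and hence an isomorphism $A\otimes\cK\cong B\otimes\cK$ inducing the given map on $\K_0$. So $A$ and $B$ become hereditary subalgebras of $B\otimes\cK$ with the same scale.

Choose increasing approximate units of projections $(p_n)$ for $A$ and $(q_n)$ for $B$ with $[p_1]\le[q_1]\le[p_2]\le\cdots$. By cancellation, there are partial isometries $v_n$, each extending the previous one, with $v_n^*v_n=p_n$ and $q_{n-1}\le v_nv_n^*\le q_n$, where $q_0=0$. The maps $\Ad(v_n)$ define an isomorphism $A\to B$.
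\end{proof}

\begin{corollary}\label{totalcu}
For the algebras of Theorem \ref{main}, the total Cuntz semigroup with the class of the unit is a complete invariant. So is the unitary Cuntz semigroup with the class of the unit. Moreover, each of these algebras is isomorphic to its opposite.
\end{corollary}
\begin{proof}
Both semigroups determine the ordered K-theory and the class of the unit \cite[Sections 2 and 5]{AL1}. The opposite algebra satisfies the same hypotheses and has an isomorphic invariant.
\end{proof}

Theorem \ref{free} holds without real rank zero, but our removal of the coefficients uses projections throughout. We end with two questions that the present arguments do not answer.

\begin{question}
Are unital, simple, separable, nuclear $C^*$-algebras of stable rank one which satisfy the UCT classified by the total Cuntz semigroup with the class of the unit?
\end{question}

\begin{question}
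Which simple Riesz groups occur as the ordered $\K_0$-groups of the algebras in Theorem \ref{main}?
\end{question}

\end{document}
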